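# Cohomology of line bundles on spherical varieties: a Demazure–Bott formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give one formula for the cohomology of every line bundle on every complete complex spherical variety. The multiplicities are reduced Betti numbers of explicit semialgebraic subsets of the open Borel orbit. The formula extends Demazure's theorem on toric varieties and incorporates the $\rho$-shift of Borel–Weil–Bott. As an application, the moment map of any invariant metric restricts the simple modules that occur in each degree.

## Introduction

Let $G$ be a connected complex reductive group, $X$ a complete spherical $G$-variety and $\mathcal L$ a $G$-linearized line bundle on $X$. Which simple $G$-modules occur in $H^d(X,\mathcal L)$, and how often?

Brion [Br1] answered this for $d=0$. In all degrees, the answer is due to Bott [Bo] for flag varieties and to Demazure [Dm] for toric varieties. Kato [Ka] and Tchoudjem [T1] treated group compactifications, Tchoudjem [T2] wonderful varieties of minimal rank, and Dejoncheere and Chary [DC] horospherical varieties. For special line bundles on complete symmetric varieties, [T3] gives Euler characteristics and upper bounds, with exact answers in two examples of rank two.

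We answer the question for all $X$ and $\mathcal L$. In Demazure's formula, the multiplicity of a weight is the reduced cohomology of the region where the rational section of that weight is very large. We show that this remains true on a spherical variety, with three changes:

- the torus is replaced by the open Borel orbit;
- the section is multiplied by the square root of an anticanonical section;
- weights are taken modulo the little Weyl group, and Bott's rule is applied to them.

Like Demazure's, the answer is topological. We do not reduce it to a closed sum such as that of [T2].

The method of [T2] splits a Grothendieck–Cousin complex, and relies on all torus fixed points lying in the closed orbit. We argue differently. For generic weights we use Knop's invariant differential operators and the Riemann–Hilbert correspondence. A key lemma then moves any regular weight to a generic one by translation functors. Its proof reduces to rank one, in the manner of Gindikin and Karpelevich; related reductions appear in [Kn4], [Sa] and [T2]. The reduction requires no list of rank one varieties.

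## 1. Notation concerning the group

After a finite cover, $G$ is the product of a torus and a simply connected semisimple group. Fix a Borel subgroup $B=TU$, and a maximal compact subgroup $G_c$ such that $T_c=G_c\cap T$ is maximal compact in $T$. Lie algebras are written in gothic letters.

Let $\mathcal X$ be the character lattice of $T$; its elements are called *weights*. Let $W$ be the Weyl group, $(\,,)$ an invariant scalar product, $\rho$ the half-sum of the positive roots, and $w*\nu=w(\nu+\rho)-\rho$.

We call $\nu$ *regular* if $\langle\nu+\rho,\beta^\vee\rangle\ne0$ for every root $\beta$. For a regular weight $\nu$ there is a unique $w\in W$ such that $\nu^+=w*\nu$ is dominant, and we put $\ell(\nu)=\ell(w)$. The simple module of highest weight $\mu$ is $V(\mu)$.

## 2. Spherical varieties

We refer to [Ti] for the general theory. A complete spherical variety has rational singularities and admits an equivariant resolution that is projective and toroidal. Pulling back to it preserves cohomology. So from now on **$X$ is smooth, projective and toroidal**. Every wonderful variety has these properties.

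### 2.1. Divisors

Let $\Omega$ be the open $B$-orbit. Its complement is a union of prime divisors $D_1,\dots,D_m$, with canonical sections $f_i$. Let $I$ index the $G$-stable ones. Their union is the complement of the open $G$-orbit.

Let $P$ be the stabilizer of $\Omega$, $L\supset T$ its Levi subgroup, and $2\rho_P$ the sum of the roots of its unipotent radical. By [Br3] and [Lu], the bundle $\omega_X^{-1}$ has a $B$-eigensection of weight $2\rho_P$, with divisor $\sum\kappa_iD_i$. One has $\kappa_i=1$ unless $D_i$ is a color moved by a simple root $\alpha$ of type $b$. In that case $\kappa_i=\langle2\rho_P,\alpha^\vee\rangle$.

Give each $\mathcal O(D_i)$ a quotient of two $G_c$-invariant Fubini–Study metrics.

### 2.2. The positive part of the open orbit

Let $\Lambda\subset\mathcal X$ be the lattice of weights of rational $B$-eigenfunctions. Normalize these functions to equal $1$ at a base point of $\Omega$. Put
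$$\Omega^+=\{x\in\Omega:\text{ every normalized eigenfunction is real and positive at }x\}.$$
This is an orbit of $U\exp(i\mathfrak t_c)$, diffeomorphic to a real vector space. It is stable under $T_0=\bigcap_{\chi\in\Lambda}\ker\chi$. Let $\Pi$ be the finite group $\pi_0(T_0)=\pi_0(T_0\cap T_c)$.

### 2.3. Spherical roots

Let $\Sigma\subset\Lambda$ be the set of spherical roots. They are primitive, linearly independent, and nonnegative combinations of simple roots. For $\gamma\in\Sigma$ put $\gamma^\vee=2\gamma/(\gamma,\gamma)$. The orthogonal reflections $s_\gamma$ generate the little Weyl group $W_X$ [Br2]. We let $W_X$ act by $*$ as well.

### 2.4. Weights of a line bundle

Choose a rational $B$-eigensection of $\mathcal L$, of weight $\nu_0$, and put
$$\mathcal X(\mathcal L)=\mathcal X\cap(\nu_0+\Lambda\otimes\mathbb Q).$$
This set is stable under the $*$-action of $W_X$ (see §4). Each $\nu\in\mathcal X(\mathcal L)$ is the weight of a possibly multivalued rational eigensection. Write its divisor as $\sum n_i(\nu)D_i$, with $n_i(\nu)\in\mathbb Q$.

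The restriction of $\nu-\nu_0$ to $T_0$ is a character $\varepsilon_\nu$ of $\Pi$. It is trivial exactly when the section is single-valued.

## 3. Cohomology of line bundles

For $\nu\in\mathcal X(\mathcal L)$ define
$$\varphi_\nu=\prod_{i=1}^m\|f_i\|^{\,n_i(\nu)+\kappa_i/2},\qquad \Omega^+(\nu)=\{x\in\Omega^+:\varphi_\nu(x)>c\}\quad(c\gg0).$$
By semialgebraic triviality [Ha], the inclusions between these sets are homotopy equivalences for large $c$. The group $\Pi$ acts on their reduced cohomology with complex coefficients. A subscript denotes an isotypic part, and $\widetilde H^{-1}(\emptyset)=\mathbb C$.

**Theorem 3.1.** *For every $G$-linearized line bundle $\mathcal L$ on $X$ and every $d$, there is an isomorphism of $G$-modules*
$$\boxed{\;H^d(X,\mathcal L)\;\simeq\bigoplus_{\substack{\nu\in\mathcal X(\mathcal L)/W_X\\ \nu\ \mathrm{regular}}}V(\nu^+)\otimes\widetilde H^{\,d+\ell(\nu)-1}\big(\Omega^+(\nu)\big)_{\varepsilon_\nu}\;}$$
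*Here $\nu$ runs over any set of representatives of the regular orbits of the $*$-action.*

**Remarks.** (1) The independence of the representative is part of the statement.

(2) Suppose $\nu$ is regular, $\varepsilon_\nu=1$, and $k>0$ is odd. Replacing $(\mathcal L,\nu)$ by $(\mathcal L^k\otimes\omega_X^{(1-k)/2},\,k\nu+(k-1)\rho_P)$ replaces $\varphi_\nu$ by its $k$-th power. It preserves $\ell(\nu)$, by Lemma 4.1 below. So the two multiplicity spaces agree in every degree.

### 3.1. Special cases

**Toric varieties.** Here $\Omega^+$ is the vector space containing the fan. Up to a bounded function, $\log\varphi_\nu$ is piecewise linear, with value $-n_i(\nu)-\frac12$ on the $i$-th ray generator. So $\Omega^+(\nu)$ has the cohomology of the subcomplex spanned by the rays with $n_i(\nu)<0$. This is Demazure's formula.

**Flag varieties.** There is a single weight $\nu$. Bott's theorem amounts to saying that $\Omega^+(\nu)$ has the cohomology of a sphere of dimension $2\ell(\nu)-1$. On $\mathbb P^1$ this is visible from $\varphi_\nu(x)=(1+|x|^2)^{-(\nu+1)/2}$.

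**A wonderful variety not of minimal rank.** Let $G=SL_2$, $X=\mathbb P^1\times\mathbb P^1$ and $\mathcal L=\mathcal O(p,q)$. The $D_i$ are the two rulings through $(\infty,\infty)$ and the diagonal. It suffices to take $\nu\ge0$ with $\nu\equiv p+q$ modulo $2$, and
$$n_1=\tfrac12(\nu+p-q),\qquad n_2=\tfrac12(\nu-p+q),\qquad n_3=\tfrac12(p+q-\nu).$$
Blow up $(\infty,\infty)$. The sphere at infinity of $\Omega^+\simeq\mathbb R^3$ becomes a pair of pants with three caps. The function $\varphi_\nu$ tends to infinity on the $i$-th cap when $n_i<0$, and on the pants when $n_1+n_2+n_3+\frac32<0$. The noncontractible cases are:

| $\Omega^+(\nu)$ | degree $d$ | range of $\nu$ |
|---|---|---|
| empty | $0$ | $\lvert p-q\rvert\le\nu\le p+q$ |
| two discs | $1$ | $\lvert p+q+2\rvert\le\nu\le\lvert p-q\rvert-2$ |
| annulus | $2$ | $\lvert p-q\rvert\le\nu\le-p-q-4$ |

This agrees with the Künneth and Clebsch–Gordan formulas.

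**Complete quadrics.** Here $\Omega^+$ consists of the complex symmetric matrices $q$ of determinant $1$ whose leading principal minors $\Delta_j$ are positive. All $\kappa_i$ equal $1$. The norms $\|f_i\|$ are
$$\frac{\Delta_j(q)}{\|\wedge^jq\|}\quad\text{and}\quad\frac{\|\wedge^{j-1}q\|\,\|\wedge^{j+1}q\|}{\|\wedge^jq\|^2}.$$

### 3.2. A vanishing theorem

Let $h$ be any smooth $G_c$-invariant metric on $\mathcal L^2\otimes\omega_X^{-1}$, with no positivity assumption. Define its halved moment map by
$$\langle\Phi_h(x),\xi\rangle=\tfrac12\tfrac{d}{dt}\Big|_{t=0}\log\|\exp(t\xi)v\|_h,$$
where $\xi\in\mathfrak g$ and $v$ is a nonzero vector over $x$. Regard weights as real linear forms on $\mathfrak g$ that vanish on $\mathfrak g_c\oplus\mathfrak u$.

**Corollary 3.2.** *If $V(\mu)$ occurs in some $H^d(X,\mathcal L)$, then there is a regular $\nu\in\mathcal X(\mathcal L)$ with $\nu^+=\mu$ such that $\nu+\rho_P\in\Phi_h(X)$ for every $h$.*

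For the Euler characteristic, this constraint comes from the theorem of Paradan and Vergne [PV] on compact Spin$^c$ manifolds. The corollary also controls the modules that cancel in the alternating sum.

*Proof.* Let $\psi$ be half the logarithm of the $h$-norm of the eigensection of weight $2\nu+2\rho_P$. Then $\psi-\log\varphi_\nu$ is bounded. The derivative of $\psi$ along $\xi\in i\mathfrak t_c\oplus\mathfrak u$ is $\langle\Phi_h-\nu-\rho_P,\xi\rangle$.

Suppose that $\nu+\rho_P\notin\Phi_h(X)$. Choose $\xi(x)$ smoothly on $X$ so that this pairing equals $1$. The resulting vector field is complete, preserves $\Omega^+$, and increases $\psi$ at unit speed. So every set $\{\psi>c\}\subset\Omega^+$ is contractible. These sets are cofinal with the sets $\{\varphi_\nu>c\}$. Hence $\nu$ contributes nothing in Theorem 3.1. ∎

The rest of the paper proves Theorem 3.1. Generic weights are treated in §6. In §7 we deduce the theorem from the key lemma, which is proved in §§8–10.

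## 4. The Cox ring and its invariant operators

Let $\widehat X\to X$ be the universal torsor, under the torus $S$ with character group $\operatorname{Pic}X$. It is smooth and quasi-affine. Linearizing a basis of $\operatorname{Pic}X$ makes it a spherical $G\times S$-variety with spherical roots $\Sigma$. Twisting by a character of $G$, we may assume that $\mathcal L$ has the resulting linearization.

From now on $G,B,T$ include the factor $S$. Let $\widehat X^0$ and $\widehat\Omega$ be the open $G$-orbit and the open $B$-orbit. The $f_i$ are functions on $\widehat X$, and
$$f=(f_1,\dots,f_m):\widehat\Omega\to(\mathbb C^*)^m$$
is a smooth map whose fibers are the $U$-orbits.

The weights $e_i$ of the $f_i$ are dominant and linearly independent. We use them to identify $\mathbb Z^m$ with a sublattice of $\mathcal X$, and $\mathbb C^m$ with a subspace of $\mathfrak t^*$. The Cox ring is then
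$$A=\mathcal O(\widehat X)=\bigoplus_{n\in\mathbb N^m}V(n),$$
and $f^n$ is a highest weight vector of $V(n)$. The pair $(\mathcal L,\nu)$ corresponds to the weight $n=(n_i(\nu))\in\mathbb Q^m\cap\mathcal X$. We write $\varphi_n$, $\Omega^+(n)$ and $\varepsilon_n$ accordingly.

The roots of $L$ are those whose coroots vanish on $\mathbb C^m$. The vector $\kappa=(\kappa_i)$ differs from $2\rho_P$ by a character of $G$. If $\kappa_i>1$, the simple root $\alpha$ of §2.1 satisfies $\langle z,\alpha^\vee\rangle=z_i$ for all $z\in\mathbb C^m$ [Ti, §30]. Put
$$\bar z=z+\kappa/2 .$$
Then $\overline{w*z}=w\bar z$ for $w\in W_X$.

**Lemma 4.1.** *Let $z$ be a regular point of $k^m$, for a field $k\supset\mathbb C$.*

*(i) If $\beta$ is not a root of $L$ and $\langle z,\beta^\vee\rangle\in\mathbb Z$, then $\langle\bar z,\beta^\vee\rangle$ is nonzero and has the sign of $\langle z+\rho,\beta^\vee\rangle$.*

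*(ii) If $z_i\in\mathbb Z$, then $\bar z_i\ne0$. Moreover $\bar z_i>0$ if and only if $z_i\ge0$.*

*Proof.* Any $W_L$-conjugate of $\beta^\vee$ is joined to $\beta^\vee$ by a chain of coroots whose successive differences are simple coroots of $L$, up to sign. Along this chain the pairing with $z+\rho$ changes by $\pm1$ and never vanishes. So it keeps its sign. Averaging over $W_L$ gives (i).

Part (ii) is clear if $\kappa_i=1$. Otherwise apply (i) to $\alpha$. ∎

Write $\mathcal D$ for differential operators, $\mathbb C[s]$ for polynomial functions on $\mathbb C^m$, and $\mathfrak z=\mathcal D(\widehat X^0)^G$. We use the following results.

**(K1)** Each $z\in\mathfrak z$ is regular on $\widehat X$ and acts on $V(n)$ by the value $z(n)$ of a polynomial. This identifies $\mathfrak z$ with the $*$-invariants of $W_X$ in $\mathbb C[s]$. The linear action of $W_X$ preserves $\mathbb Z^m$. The $*$-action of each $w\in W_X$ on $\mathbb C^m$ is induced by a unique element of $W$, again denoted $w$. See [Kn2], [Kn3].

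**(K2)** The ring $\operatorname{gr}\mathfrak z$ is polynomial, and $T^*\widehat X\to\operatorname{Spec}\operatorname{gr}\mathfrak z$ is flat [Kn1, Satz 6.6], [Kn3]. Hence the differential operators on any affine open subset of $\widehat X$ form a free right $\mathfrak z$-module.

**(K3)** In $A$, the product $V(e)V(n)$ is a sum of modules $V(n+e-\delta)$ with $\delta$ in the cone spanned by $\Sigma$. See [Br2], [Ti].

The algebra $\mathfrak z$ acts on $H^d(\widehat X,\mathcal O)=\bigoplus_{\mathcal L}H^d(X,\mathcal L)$. Let $H^d_n$ be the generalized eigenspace for the character $z\mapsto z(n)$. The center $Z(\mathfrak g)$ of $U(\mathfrak g)$ acts through $\mathfrak z$. So $H^d_n=0$ unless $n$ is a regular weight, and in that case
$$H^d_n=V(n^+)\otimes M^d(n).$$
Theorem 3.1 therefore follows from
$$M^d(n)\simeq\widetilde H^{\,d+\ell(n)-1}(\Omega^+(n))_{\varepsilon_n}\quad\text{for every regular }n\in\mathbb Q^m\cap\mathcal X.\tag{1}$$

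We also need operators that lower the order along the boundary. For $i\in I$, the vector $e_i$ is fixed by $W_X$. Define $q_i\in\mathfrak z$ by
$$q_i(s)=\prod_{w\in W_X}(w*s)_i .$$
It kills $V(n)$ when $n_i=0$, so $q_iA\subset f_iA$. Hence $g_i=f_i^{-1}q_i$ is a regular differential operator on $\widehat X$, and
$$g_if^s=q_i(s)f^{s-e_i}.\tag{2}$$

## 5. Distributions supported at a point

Choose $x_0\in\widehat\Omega$ above the base point, and scale the $f_i$ so that $f_i(x_0)=1$. Let $H$ be the stabilizer of $x_0$, and $E$ the space of distributions supported at $x_0$. Thus $E=\mathbb C\otimes_{U(\mathfrak h)}U(\mathfrak g)$ is a right $U(\mathfrak g)$-module with a compatible action of $H$. The algebra $\mathfrak z$ acts on it on the right. For any finite-dimensional $G$-module $V$,
$$\operatorname{Hom}_{\mathfrak g,H}(E,V^*\otimes E)=(V^*\otimes E)^H=\operatorname{Hom}_G(V,\mathcal D(\widehat X^0)).\tag{3}$$
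Since the fibers of $f$ are the $U$-orbits, the map $u\mapsto u(f^s)$ gives
$$E/E\mathfrak u\simeq\mathbb C[s].\tag{4}$$

Beilinson and Bernstein [BB2] proved that a nonzero finitely generated $U(\mathfrak g)$-module has nonzero coinvariants under the nilradical of a general Borel subalgebra. Since $HB$ is open in $G$, this has the following consequence over any field containing $\mathbb C$.

**(C)** *A nonzero finitely generated $(\mathfrak g,H)$-module $N$ satisfies $N/N\mathfrak u\ne0$.*

Put $F=\operatorname{Frac}\mathfrak z$ and $K=\mathbb C(s)$.

**Lemma 5.1.** *The $\mathfrak z$-module $E$ is torsion-free. The $(\mathfrak g,H)$-module $E_F=E\otimes_{\mathfrak z}F$ is absolutely simple.*

*Proof.* Suppose that all $H$-translates of $u\in E$ vanish under (4). Then $u$ kills all $H$-translates of all $f^n$. These span $A$, so $u=0$ by quasi-affineness. Thus $E$ embeds in a product of copies of $\mathbb C[s]$, and is torsion-free.

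Let $N\subsetneq E_F$ be a submodule. The space $E_F/E_F\mathfrak u=K$ is simple over $F\otimes U(\mathfrak t)$. By (C) applied to $E_F/N$, the image of $N$ in $K$ is proper, hence zero. As $N$ is $H$-stable, $N=0$.

Finally $\operatorname{End}E_F=F$ by (3). ∎

## 6. Cohomology for generic weights

Choose a resolution $\widetilde X\to X$ that is an isomorphism over $\Omega$, such that $\widetilde X\setminus\Omega=\bigcup C_j$ has simple normal crossings. Put
$$\tau_j(z)=\sum_iz_i\operatorname{ord}_{C_j}f_i .$$
These linear forms are nonzero and have nonnegative coefficients. Let $\pi:Y=\widetilde X\times_X\widehat X\to\widehat X$ be the projection.

For a weight $b\in\mathbb Q^m$, the branches of $f^b$ span a local system $\mathcal E_b$ on $\widehat\Omega$. It depends only on $b$ modulo $\mathbb Z^m$. For a set $J$ of indices, extend $\mathcal E_b$ by zero across the divisors above the $C_j$ with $j\in J$, and by derived direct image across the others. Call the resulting complex $\mathcal F(b,J)$.

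**Proposition 6.1.** *There is a nonzero polynomial $p\in\mathbb C[s]$ such that, for every regular weight $b$ with $p(b)\neq0$,*
$$M^{\bullet-\ell(b)}(b)\otimes\wedge^\bullet\mathbb C^m\simeq H^\bullet\big(Y,\mathcal F(b,\{j:\tau_j(b)<0\})\big).$$

*Proof.* On $\widehat X$, consider the Chevalley complex $\mathcal C=\mathcal D\otimes\wedge^\bullet\mathfrak u$ and the module $\mathcal N=\mathcal Df^s=\mathcal D[s]f^s$. The algebra $Z=U(\mathfrak t)\otimes\mathfrak z$ acts on both by $\mathcal D$-linear endomorphisms, compatibly with the natural map $\mathcal C\to\mathcal N$. On $\mathcal N$ it acts through a surjection $Z\to\mathbb C[s]$. Let $\mathfrak q$ be the kernel of this surjection.

*Step 1: the map $\mathcal C_{\mathfrak q}\to\mathcal N_{\mathfrak q}$ is a quasi-isomorphism.*

The generic point $s$ is regular. By the Casselman–Osborne lemma, the homology of $\mathcal C_{\mathfrak q}$ is the weight $s$ part of the $\mathfrak u$-homology of $\mathcal D\otimes_{\mathfrak z}K$.

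Letting the Borel subgroup vary gives a $G$-equivariant complex on $\widehat X^0\times G/B$. Its restriction to $\widehat X^0\times\{B\}$ is $\mathcal C_{\mathfrak q}$. Its restriction to $\{x_0\}\times G/B$ is the derived localization of $E\otimes_{\mathfrak z}K$. Both restrictions are exact and faithful on equivariant quasi-coherent sheaves.

The integral roots of $s$ are the roots of $L$, and $s$ is dominant for them. By the localization theorem [BB1] and Lemma 5.1, the derived localization is a simple $H$-equivariant module in degree zero. It is nonzero on the open $H$-orbit by (4), so it has no sections supported off that orbit. Thus, over $\widehat X^0$, the complex $\mathcal C_{\mathfrak q}$ is a single sheaf with no sections supported off $\widehat\Omega$.

The same holds over $\widehat X$, because each $f_i$ with $i\in I$ acts invertibly on $\mathcal D\otimes_{\mathfrak z}F$. To see this, move powers of $f_i^{-1}$ to the right, and use $f_i^{-N}=g_i^N(f_i^Ng_i^N)^{-1}$ with $0\ne f_i^Ng_i^N\in\mathfrak z$.

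Finally, $\mathcal D/\mathcal D\mathfrak u\to\mathcal N$ is surjective, and is an isomorphism on $\widehat\Omega$. This proves Step 1.

*Step 2: specialization.*

The homology of the cone of $\mathcal C\to\mathcal N$ is coherent, so it is killed by some $z\in Z\setminus\mathfrak q$. Assume that $z(b)\neq0$.

Choose $\mathfrak t_1\subset\mathfrak t$ with $U(\mathfrak t_1)\simeq\mathbb C[s]$. Let $\mathcal C_b$ and $\mathcal N_b$ be the derived specializations at $b$ over $U(\mathfrak t_1)$. Their global Ext groups into $\mathcal O$ agree after localization at the point $b$ of $\operatorname{Spec}Z$. Those of $\mathcal N_b$ are already supported at that point.

The complex $R\operatorname{Hom}(\mathcal C,\mathcal O)$ is the $\mathfrak u$-cochain complex of the Čech complex of a $T$-stable affine cover. The algebra $\mathfrak t_1$ acts semisimply on it. So specialization takes a weight space and tensors it with $\wedge^\bullet\mathbb C^m$. By Kostant's theorem, the weight $b$ occurs once in $H^\bullet(\mathfrak u,V(b^+))$, in degree $\ell(b)$. Therefore
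$$\operatorname{Ext}^\bullet_{\mathcal D}(\mathcal N_b,\mathcal O_{\widehat X})\simeq M^{\bullet-\ell(b)}(b)\otimes\wedge^\bullet\mathbb C^m.$$

*Step 3: normal crossings.*

Let $\widetilde{\mathcal N}$ be the $\mathcal D_Y[s]$-module induced from the logarithmic connection $\mathcal O_Y[s]f^s$. In local coordinates, after conjugation by powers of units, its relations are $y_j\partial_j-\tau_j(s)$ for the boundary coordinates and $\partial_k$ for the others. Their symbols form a regular sequence, so $\widetilde{\mathcal N}$ is flat over $\mathbb C[s]$.

Over $K$, both $\pi_+\widetilde{\mathcal N}$ and $\mathcal N$ are the direct image of $\mathcal O_{\widehat\Omega}f^s$, by Bernstein's functional equation. By coherence, they are isomorphic after inverting a nonzero polynomial. For $b$ outside its zero set, adjunction for the proper map $\pi$ gives
$$\operatorname{Ext}^\bullet(\mathcal N_b,\mathcal O_{\widehat X})\simeq\operatorname{Ext}^\bullet(\widetilde{\mathcal N}_b,\mathcal O_Y).$$

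The module $\widetilde{\mathcal N}_b$ is regular holonomic. So the right side is the cohomology of its analytic solution complex [HTT].

In one variable, the solution complex of $y\partial-\tau$ is the derived direct image from $y\ne0$ if $\tau\in\mathbb Z_{\ge0}$. It is the extension by zero if $\tau\in\mathbb Z_{<0}$. If $\tau\notin\mathbb Z$, it equals both. Taking products gives the stated complex $\mathcal F$. ∎

## 7. From generic weights to all weights

### 7.1. The topological side

**Lemma 7.1.** *For every weight $n\in\mathbb Q^m$,*
$$H^\bullet\big(Y,\mathcal F(n,\{j:\tau_j(\bar n)<0\})\big)\simeq\widetilde H^{\bullet-1}(\Omega^+(n))_{\varepsilon_n}\otimes\wedge^\bullet\mathbb C^m.$$

*Proof.* Let $\iota:\widehat\Omega\to Y$ be the inclusion, and put
$$\mathcal G=\varinjlim_c\,R\iota_*R\Gamma_{\{\varphi_n\le c\}}\mathcal E_n .$$
Locally $\varphi_n=u\prod|y_j|^{\tau_j(\bar n)}$, with $u$ smooth and positive. Near a point where no exponent is negative, $\varphi_n$ is bounded, so $\mathcal G=R\iota_*\mathcal E_n$ there.

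At a point where some exponent is negative, absorb $u$ into the corresponding coordinate. In a punctured polydisc, the condition $\varphi_n>c$ then defines a nonempty convex set of values of the $\log|y_j|$. The inclusion of $\{\varphi_n>c\}$ is a homotopy equivalence, so the stalk of $\mathcal G$ vanishes. Hence $\mathcal G$ is the complex $\mathcal F$ of the statement.

The space $Y$ retracts over $\widetilde X$ onto a compact torus bundle, and the complexes are locally constant along the fibers. So cohomology commutes with the limit. The left side of the lemma is therefore $H^\bullet(\widehat\Omega,\{\varphi_n>c\};\mathcal E_n)$ for large $c$.

Choose a subtorus $T_1\subset T_c$ that maps onto $(S^1)^m$ with finite kernel $\Pi_1$. Put $\widehat\Omega^+=\{f_i>0\text{ for all }i\}$. Then
$$\widehat\Omega=(T_1\times\widehat\Omega^+)/\Pi_1 .$$
On this cover $\mathcal E_n$ is trivial, with descent character $n^{\pm1}|_{\Pi_1}$. The map $\widehat\Omega^+\to\Omega^+$ is a bundle with contractible fibers. The group $\Pi_1$ maps onto $\Pi$, and $n|_{\Pi_1}$ is the pullback of $\varepsilon_n$. It acts trivially on $H^\bullet(T_1)=\wedge^\bullet\mathbb C^m$.

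The Künneth formula now gives the result, since $\Omega^+$ is contractible. The sign in $n^{\pm1}$ does not matter, because the representation of $\Pi$ on cohomology is defined over $\mathbb Q$. ∎

### 7.2. The key lemma

Let $\Theta$ be the finite set of nonzero linear forms on $\mathbb C^m$ of the following three kinds:
$$z\mapsto\langle z,\beta^\vee\rangle,\qquad z\mapsto(wz)_i,\qquad z\mapsto\langle wz,\gamma^\vee\rangle .$$
Here $\beta$ is a root, $w\in W_X$ and $\gamma\in\Sigma$.

**Lemma 7.2 (key lemma).** *Let $n\in\mathbb Q^m$ be a regular weight and $b\in n+\mathbb Z^m$. Suppose that $\theta(\bar n)\,\theta(b-n)\ge0$ for all $\theta\in\Theta$. Then $b+\rho$ lies in the same open Weyl chamber as $n+\rho$, and $M^d(b)\simeq M^d(n)$ for all $d$.*

We prove this in §10.

### 7.3. Proof of Theorem 3.1

Let $n$ be a regular weight, and put $v=\bar n+\epsilon(1,\dots,1)$ with $\epsilon>0$ small. Each form in $\Theta\cup\{\tau_j\}$ that is nonzero at $\bar n$ has the same sign at $v$. If $\tau_j(\bar n)=0$, then $\tau_j(v)>0$.

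The large lattice vectors in a thin open cone around $v$ are Zariski dense. Choose one, $e$, such that $b=n+e$ satisfies $p(b)\ne0$. The key lemma applies to $n$ and $b$. Moreover
$$\mathcal E_b=\mathcal E_n,\qquad\{j:\tau_j(b)<0\}=\{j:\tau_j(\bar n)<0\}.$$
Combine Proposition 6.1 with Lemmas 7.1 and 7.2, and cancel the factor $(1+t)^m$ from the Poincaré polynomials. This gives (1). ∎

## 8. Translation functors

Let $R=\mathbb C[s]_{\mathfrak p}$, for a prime $\mathfrak p\subset(s_1,\dots,s_m)$. A *parameter* is a point $\lambda=w*(s+z)\in R^m$, where $w\in W_X$ and $z\in\mathbb Q^m$ is a weight. Put $E_\lambda=E\otimes_{\mathfrak z}R$, where $\mathfrak z\to R$ is evaluation at $\lambda$. Thus $E_{w*\lambda}=E_\lambda$.

Suppose that $\lambda$ is regular modulo $\mathfrak p$, and let $\Delta(\lambda)$ be the Verma module over $R$. For a right module $N$ with the central character of $\Delta(\lambda)$, put
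$$h_w(N)=N\otimes_{U(\mathfrak g)\otimes R}\Delta(w*\lambda),\qquad\text{so that}\qquad N/N\mathfrak u=\bigoplus_{w\in W}h_w(N).$$
By (4), $h_w(E_\lambda)=R$ for $w\in W_X$, and $h_w(E_\lambda)=0$ otherwise.

Let $e\in\mathbb Z^m$. We call $\lambda$ and $\lambda+e$ *compatible* if, modulo $\mathfrak p$, both are regular and the integral pairings of $\lambda+\rho$ and $\lambda+e+\rho$ with coroots have the same signs. Let $V$ be the simple module with extremal weight $e$. For compatible parameters, let $\Psi_eN$ be the summand of $V^*\otimes N$ with central character $\lambda+e$. The translation principle [BG] gives the following.

**(T1)** One has $\Psi_{e'}\Psi_e\simeq\Psi_{e+e'}$, and evaluation $V\otimes V^*\to\mathbb C$ induces $\Psi_{-e}\Psi_e\simeq\mathrm{id}$.

**(T2)** The corresponding summand of $V\otimes\Delta(w*\lambda)$ is $\Delta(w*(\lambda+e))$. It is generated by the projection of $v\otimes1$, where $v\neq0$ has weight $we$. With (T1), this gives natural isomorphisms $h_w(\Psi_eN)\simeq h_w(N)$.

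These facts are usually stated over a field, but they hold over $R$. Indeed, the only weight $\eta$ of $V$ with $\lambda+\eta\in W*(\lambda+e)$ modulo $\mathfrak p$ is $e$, and it has multiplicity one. So the summand is cut out by an element of $Z(\mathfrak g)\otimes R$ and has exact central character. By [BG] and Kostant's freeness theorem, the natural transformations between tensor functors form finite free $R$-modules, compatibly with base change. Isomorphisms therefore lift from the residue field.

For a morphism $\psi:E_{\lambda+e}\to\Psi_eE_\lambda$ and $w\in W_X$, we may thus regard $h_w(\psi)$ as an element of $R$, defined up to a unit.

Fix $\gamma\in\Sigma$, put $\sigma=s_\gamma$, and choose a representative $\dot\sigma\in N_G(T)$. For $e,a\in\mathbb N^m$, define $c_e(a)\in\mathbb C$ by
$$\text{the component of }(\dot\sigma f^e)\,f^a\text{ in }V(a+\sigma e)\text{ is }c_e(a)\,f^{a+\sigma e}.$$
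If $a+\sigma e\notin\mathbb N^m$, put $c_e(a)=0$.

**Lemma 8.1.** *Let $\lambda$ and $\lambda+e$ be compatible.*

*(i) Over $K$, the morphisms $E_{\lambda+e}\to\Psi_eE_\lambda$ form a line, and its nonzero elements are isomorphisms.*

*(ii) If $e\in\mathbb N^m$, multiplication by $V(e)\subset A$ defines a morphism $\operatorname{mul}_e$ over $R$. The function $c_e$ agrees generically with a nonzero rational function, and*
$$h_1(\operatorname{mul}_e)=1,\qquad h_\sigma(\operatorname{mul}_e)=c_e(\sigma*\lambda).$$

*(iii) If $\mathfrak p$ has height one and all $h_w(\psi)$ with $w\in W_X$ are units, then $\psi$ is an isomorphism.*

*Proof.* Over $K$, both modules are absolutely simple, by Lemma 5.1 and (T1).

Let $e\in\mathbb N^m$. By (3), multiplication followed by projection gives a map $E\otimes_{\mathbb C}R\to\Psi_eE_\lambda$. Precompose it with $z-z(\lambda+e)$, for $z\in\mathfrak z$. By (4), the composite vanishes on $h_1$. So it is not surjective over $K$, and it is zero by simplicity and torsion-freeness. The map therefore factors through $E_{\lambda+e}$. This defines $\operatorname{mul}_e$.

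We have $h_1(\operatorname{mul}_e)=1$ because $f^ef^\lambda=f^{\lambda+e}$. So $\operatorname{mul}_e$ is an isomorphism over $K$. Since $\mathbb N^m$ generates $\mathbb Z^m$, part (i) follows from (T1).

By (T2), the product map sends the projection of $\dot\sigma f^e\otimes f^{\sigma*\lambda}$ to $h_\sigma(\operatorname{mul}_e)f^{\sigma*(\lambda+e)}$. Specialize $\sigma*\lambda$ to a general $a\in\mathbb N^m$. The projection then selects $V(a+\sigma e)$, and the coefficient becomes $c_e(a)$. This rational function is nonzero by (i). This proves (ii).

In (iii), $\psi$ is injective by (i) and torsion-freeness. Its cokernel $N$ is finitely generated over $U(\mathfrak g)\otimes R$ and is killed by a power of $\mathfrak p$. It has zero $\mathfrak u$-coinvariants. By (C), $N/\mathfrak pN=0$, so $N=0$. ∎

## 9. A computation in rank one

Keep $\gamma$ and $\sigma$ as above. The numbers $k_i=\langle e_i,\gamma^\vee\rangle$ are nonnegative integers, and $\sum\gamma_ik_i=2$. Choose an index $o$ with $\gamma_o\ge1$ and $k_o\geq1$. Define affine functions of $\lambda$ by
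$$x=\lambda_o,\qquad y=(\sigma*\lambda)_o,\qquad t=\langle\lambda+\rho,\gamma^\vee\rangle .$$
They satisfy $x-y=\gamma_ot$.

**Proposition 9.1.** *There is a function*
$$Q(\lambda)=\frac{\Gamma(x+c)\,\Gamma(-y)}{\Gamma(t)}\quad(c\in\mathbb C)\qquad\text{or}\qquad Q(\lambda)=\frac{\Gamma(-y)}{\Gamma(t)}$$
*such that, for every $e\in\mathbb N^m$, the function $c_e(\sigma*\lambda)$ is a nonzero constant times $Q(\lambda+e)/Q(\lambda)$.*

*Proof.* Choose an integral linear form that vanishes on $\gamma$ and is positive on the other spherical roots. By (K3), it filters $A$. The graded algebra $A'$ is isomorphic to $A$ as a $G$-module. It is a domain because $A'^U=A^U$ is one [Po]. The numbers $c_e(a)$ are the same in $A'$ as in $A$.

Put $k=\langle e,\gamma^\vee\rangle$. In $A'$,
$$V(e)V(a)\subset\bigoplus_{j=0}^kV(a+e-j\gamma).$$
The bound $j\le k$ holds because $e-j\gamma$ must be a weight of $V(e)$. The last summand is $V(a+\sigma e)$. In a product of three factors it can be reached in only one way, so
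$$c_{e+e'}(a)=c_e(a+\sigma e')\,c_{e'}(a).\tag{5}$$

Let $\operatorname{Cas}$ be the Casimir element, with eigenvalue $\operatorname{cas}(\mu)$ on $V(\mu)$. Apply
$$\prod_{j=0}^{k-1}\big(\operatorname{Cas}-\operatorname{cas}(a+e-j\gamma)\big)$$
to $(\dot\sigma f^e)f^a$. Only the last component survives, so the result has the form $N_e(a)f^{a+\sigma e}$. We have
$$\operatorname{cas}(a+e-k\gamma)-\operatorname{cas}(a+e-j\gamma)=(j-k)(\gamma,\gamma)\big(\langle a+\rho,\gamma^\vee\rangle-j\big).$$
Hence, up to a nonzero constant,
$$N_e(a)=c_e(a)\prod_{j=0}^{k-1}\big(\langle a+\rho,\gamma^\vee\rangle-j\big).\tag{6}$$

We claim that $N_e$ is a polynomial of degree at most $k$ on $\mathbb N^m$. On $V(e)\otimes V(a)$, each factor of the operator is $2\sum\xi_r\otimes\xi^r$ plus an affine function of $a$, where $(\xi_r)$ and $(\xi^r)$ are dual bases of $\mathfrak g$. For $u\in U(\mathfrak g)$ of order $l$, the quotient $(uf^a)/f^a$ is a polynomial in $a$ of degree at most $l$, with coefficients in $\operatorname{Frac}A'$. So $N_e$ is a polynomial of degree at most $k$ with such coefficients. Its values are scalars, so its coefficients are too.

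Take $e=e_i$ and put
$$d_i=-(\sigma e_i)_o=k_i\gamma_o-\delta_{io}\ge0 .$$
If $a_o<d_i$, then $a+\sigma e_i\notin\mathbb N^m$, so $N_{e_i}(a)=0$. Thus $N_{e_i}$ is divisible by $a_o(a_o-1)\cdots(a_o-d_i+1)$. The quotient is nonzero by Lemma 8.1(ii). Its degree is at most $k_i-d_i\le\delta_{io}$.

Substitute $a=\sigma*\lambda$ in (6), and put $Q_0=\Gamma(-y)/\Gamma(t)$. This gives
$$c_{e_i}(\sigma*\lambda)=r_i(\lambda)\,Q_0(\lambda+e_i)/Q_0(\lambda),$$
where $r_i$ is a nonzero constant for $i\ne o$, and $r_o$ is a nonzero affine function. By (5), $r_o(\lambda+e_i)=r_o(\lambda)$ for $i\neq o$. So $r_o$ is a constant or a multiple of some $x+c$. Formula (5) now gives the result for all $e$. ∎

## 10. Return to the key lemma

Let $n$ and $b$ be as in Lemma 7.2. By Lemma 4.1(i), $n+\rho$ and $b+\rho$ lie in the same open chamber. So $s+n$ and $s+b$ are compatible over the local ring $R_0$ of $\mathbb C^m$ at the origin. By Lemma 8.1(i), there are unique morphisms over $K$,
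$$\psi:E_{s+b}\to\Psi_{b-n}E_{s+n},\qquad\psi':E_{s+n}\to\Psi_{n-b}E_{s+b},$$
with $h_1(\psi)=h_1(\psi')=1$ in fixed $R_0$-bases. We shall show that they come from differential operators on $\widehat X$ with coefficients in $R_0$.

In the first three steps, $R=\mathbb C[s]_{\mathfrak p}$ for a prime $\mathfrak p\subset(s_1,\dots,s_m)$ of height one. Up to scalars, $\mathfrak p$ contains at most one element $\theta$ of $\Theta$. Choose its sign so that $\theta(\bar n)\ge0$ and $\theta(b-n)\ge0$. If there is no such element, put $\theta=0$. The set
$$\mathcal S=\{z\in n+\mathbb Z^m:\theta(z)\ge\theta(n)\}$$
contains $n$ and $b$, and $\theta(\bar z)\geq0$ on $\mathcal S$. We shall repeatedly use the following observation.

**(∗)** If a form in $\Theta$ is constant modulo $\mathfrak p$, it is a multiple of $\theta$. It therefore cannot take both signs at the points $\bar z$ with $z\in\mathcal S$.

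By Lemma 4.1(i) applied to $n$, the parameters $s+z$ with $z\in\mathcal S$ are mutually compatible over $R$.

**Step 1: for $z,z'\in\mathcal S$, all the $h_w$ have the same valuation.**

Take any nonzero morphism $E_{s+z'}\to\Psi_{z'-z}E_{s+z}$ over $K$, and let $d_w(z,z')$ be the valuation of $h_w/h_1$. By (T1) and (T2),
$$d_w(z,z'')=d_w(z,z')+d_w(z',z'').$$
We must prove that $d_w=0$. It suffices to show that $d_{\sigma w}=d_w$ for every $\sigma=s_\gamma$.

For $r\in R$, put $[r]=1$ if $r$ is a positive integer modulo $\mathfrak p$, and $[r]=0$ otherwise. Evaluate $x,y,t$ at $w*(s+z)$, and put
$$F_w(z)=[x+c]+[-y]-[t].$$
Omit the first term if $Q$ has no factor $\Gamma(x+c)$.

Suppose that $w(z'-z)\in\mathbb N^m$. Apply Lemma 8.1(ii) and Proposition 9.1 to the parameter $w*(s+z)$. The functors $h_1,h_\sigma$ for this parameter are the functors $h_w,h_{\sigma w}$ for $s+z$. Hence
$$d_{\sigma w}(z,z')-d_w(z,z')=F_w(z')-F_w(z).\tag{7}$$

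For arbitrary $z,z'\in\mathcal S$, put $z''=z\pm Nw^{-1}(1,\dots,1)$. Take $N$ large, and choose the sign so that $z''\in\mathcal S$. Then $w(z''-z)$ and $w(z''-z')$ both lie in $\mathbb N^m$, or both lie in $-\mathbb N^m$. By additivity, (7) holds for all pairs in $\mathcal S$.

It remains to show that $F_w$ is constant on $\mathcal S$. The term $[-y]$ is constant by Lemma 4.1(ii) and (∗). The term $[t]$ is constant by (∗), since regularity gives $t\notin\mathfrak p$. The same applies to $[-x]$ and $[-t]$.

Adding (7) for $w$ and for $\sigma w$ shows that $F_w+F_{\sigma w}$ is constant. So $[x+c]+[y+c]$ is constant.

Suppose that these two terms are not constant. Then the linear parts of $x$ and $y$ are both multiples of $\theta$. Since $x-y=\gamma_ot$, they are multiples of the linear part of $t$, which $\sigma$ negates. Put $\bar x=x+\kappa_o/2$ and $c'=c-\kappa_o/2$. The two terms are then
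$$[\bar x+c']\qquad\text{and}\qquad[-\bar x+c'].$$
By (∗), after exchanging them if necessary, $\bar x\ge0$ modulo $\mathfrak p$ throughout $\mathcal S$. The first term takes both values $0$ and $1$, so $c'$ is real and $c'\le0$. But then the second term is identically zero. This contradiction completes Step 1.

**Step 2: $\psi$ and $\psi'$ are isomorphisms over $R$.**

Choose $z\in\mathcal S$ with $z-n$ and $z-b$ both in $\mathbb N^m$, or both in $-\mathbb N^m$. By Step 1 and Lemma 8.1, the multiplication morphisms linking $z$ to $n$ and to $b$ are isomorphisms. By (T1), $E_{s+b}\simeq\Psi_{b-n}E_{s+n}$ over $R$. Comparing $h_1$ shows that $\psi$ is a unit times this isomorphism. The same argument applies to $\psi'$.

**Step 3: extension across the boundary.**

By (3), $\psi$ lies in $\operatorname{Hom}_G(V,\mathcal D(\widehat X^0))\otimes_{\mathfrak z}R$. An element of $\mathfrak z$ multiplies $\psi$ on the left by its value at $s+b$, and on the right by its value at $s+n$.

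Split $I$ into $I_+=\{i\in I:\theta(e_i)\ge0\}$ and its complement $I_-$. Let $f_\pm$ and $g_\pm$ be the products of the $f_i^N$ and of the $g_i^N$ over $I_\pm$. For large $N$, the operator $f_+\psi f_-$ has no poles. Hence neither does
$$(g_+f_+)\,\psi\,(f_-g_-).$$
By (2), this operator is $\psi$ times a product of factors $q_i(s+z)$, in each of which both $z$ and $z-e_i$ lie in $\mathcal S$.

Each such factor is a unit. Otherwise some $(w*(s+z))_i$ would lie in $\mathfrak p$. The form $z\mapsto(wz)_i$ would then take the value $\frac12$ at $\bar z$ and $-\frac12$ at $\bar z-e_i$, contradicting (∗).

So $\psi$ lies in $\operatorname{Hom}_G(V,\mathcal D(\widehat X))\otimes_{\mathfrak z}R$. The analogous statement holds for $\psi'$.

**Step 4: extension to $R_0$.**

By (K2), on each member of a finite affine cover of $\widehat X$ we can expand $\psi$ in a basis of $\mathcal D$ over $\mathfrak z$. Its coefficients lie in every height one localization of the normal ring $R_0$, hence in $R_0$. Since $R_0$ is flat over $\mathfrak z$, the local expressions glue. Thus
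$$\psi\in\operatorname{Hom}_G(V,\mathcal D(\widehat X))\otimes_{\mathfrak z}R_0,\qquad\psi'\in\operatorname{Hom}_G(V^*,\mathcal D(\widehat X))\otimes_{\mathfrak z}R_0 .$$

**Step 5: action on cohomology.**

Since $n$ is regular, evaluation at $s+n$ identifies the completion of $\mathfrak z$ at $n$ with the completion of $R_0$. So $H^d_n$ is an $R_0$-module, and similarly so is $H^d_b$. The two operators define $R_0$-linear $G$-maps
$$H^d_n\to V^*\otimes H^d_b\to H^d_n .$$
The composite is multiplication by $\sum_j\psi'(v^j)\psi(v_j)\in R_0$, where $(v_j)$ and $(v^j)$ are dual bases. By Step 2 and (T1), this element is a unit at every height one prime. It is therefore a unit, and the first map is injective.

The module $V(n^+)$ occurs exactly once in $V^*\otimes V(b^+)$. Hence $\dim M^d(n)\le\dim M^d(b)$. Exchanging $\psi$ and $\psi'$ gives the reverse inequality. This proves Lemma 7.2, and completes the proof of Theorem 3.1. ∎
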